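\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\def\D{{\cal D}}
\def\T{{\cal T}}
\def\F{{\cal F}}
\def\Sch{{\cal S}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\pf{\noindent{\sc Proof.} }
\def\epf{\hfill$\square$\medskip}

\begin{document}

\title{The mass threshold for blowing up solutions of the modified Novikov--Veselov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This article determines how much mass $M(U)=\int_{\R^2}|U|^2dx\,dy$ a solution of the modified Novikov--Veselov (mNV) equation needs in order to blow up. The threshold is $\pi$, the mass of the potentials
$$
Q_{\lambda,a}(z)=\frac{\lambda}{\lambda^2+|z-a|^2},\qquad \lambda\in\R\setminus\{0\},\ \ a\in\C,
$$
of the round sphere. We prove that

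\begin{itemize}
\item
{\sl Schwartz data with $M\le\pi$ give global Schwartz solutions, which scatter (Theorem \ref{th2});}

\item
{\sl for every $m>\pi$ there is a solution which is real-analytic outside a single point of space-time. At all times except the singular one it is a Schwartz function of mass $m$, and at the singular time its mass is $m-\pi$ (Theorem \ref{th3});}

\item
{\sl for every $m>\pi$ there are smooth compactly supported data of mass $m$ whose blow-up, with its rate and profile, is stable under all small Schwartz perturbations (Theorem \ref{th3});}

\item
{\sl for $L^2$ data with $M\le\pi$ the solution is global and scatters, with two exceptions up to symmetries: the stationary solution $Q=Q_{1,0}$, and one solution which concentrates its whole mass $\pi$ at a point (Theorem \ref{th2});}

\item
{\sl for an open dense set of Schwartz data, of any size, the solution continues through its singularities. There are finitely many of them at each moment, and each absorbs a positive integer multiple of $\pi$ of the mass (Theorem \ref{th1}).}
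\end{itemize}

Blowing up solutions of the mNV equation were found by Taimanov \cite{T15}, who applied the Moutard transformation to minimal surfaces. His example decays quadratically, and its mass drops from $3\pi$ to $2\pi$; the singularities which this method produces are discussed in \cite{T22}. Theorem \ref{th3} improves \cite[Theorem 2]{T15} in decay, in mass and in stability, and by Theorem \ref{th2} its range of masses is optimal. The theory of small $L^2$ data goes back to Schottdorf \cite{Sch}. For the opposite, defocusing, sign of the nonlinearity Nachman, Perry and Tataru \cite{NPT} proved global well-posedness and scattering for all $L^2$ data.

We use the scattering transform of the focusing Davey--Stewartson II hierarchy \cite{BC,Sung,P16}. A singularity of a solution is a zero mode of a Dirac operator acting in the spectral variable, and the threshold comes from B\"ar's eigenvalue inequality \cite{Bar} for that operator. The known facts about the transform are proved here in the form we need, since we cannot assume the potentials to be small.

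\section{Preliminary facts}

\subsection{The modified Novikov--Veselov equation}

The mNV equation \cite{Bog} for a real function $U$ of $z=x+iy$ and $t$ is
\begin{equation}
\label{mnv}
U_t=2\,{\rm Re}\Big(U_{zzz}+3U_zV+\frac32UV_z\Big),\qquad V_{\bar z}=(U^2)_z .
\end{equation}
It has the symmetries
\begin{equation}
\label{sym}
U\longmapsto\pm\lambda U(\lambda(z-a),\lambda^3(t-t_*)),\qquad\lambda>0,
\end{equation}
and the stationary solution $U=Q$, $V=-\bar z^2Q^2$.

Integrals without limits are taken over the plane, and $\Sch$ is the Schwartz space. Let $C=\bar\partial^{-1}$ and $\bar C=\partial^{-1}$ be the convolutions with $1/(\pi z)$ and $1/(\pi\bar z)$. In a product of operators a function acts by multiplication from the left.

A {\sl Schwartz solution} on an interval $I$ is a solution $U\in C^\infty(I;\Sch)$ with $V=C[(U^2)_z]$. It is determined by its value at one moment. Indeed, given two such solutions, put $h=U_1-U_2$, $u=(U_1+U_2)/2$, $v=(V_1+V_2)/2$, and let $\Pi=\partial C$, which is unitary on $L^2$. Then
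$$
h_t=2\,{\rm Re}\Big(h_{zzz}+3h_zv+\frac32hv_z+3u\,\partial\Pi[uh]+6u_z\Pi[uh]\Big).
$$
Multiply by $h$ and integrate. The first three terms give a total derivative, and the fourth gives zero because $\partial\Pi$ has an odd symbol. Hence $|\frac{d}{dt}\|h\|_2^2|\le c\|h\|_2^2$ on compact intervals.

An {\sl $L^2$-solution} is a function $U\in C(I;L^2)$ which on every compact subinterval is a uniform limit, in $L^2$, of Schwartz solutions. A solution {\sl scatters} if its $L^2$ distance from some solution of $U_t=U_{zzz}+U_{\bar z\bar z\bar z}$ tends to zero as $t\to\pm\infty$.

\subsection{The Dirac equation in quaternionic form}

In the rest of this section the variable is $k=\rho e^{i\varphi}$. For functions with values in $\HH=\C\oplus\C j$ put $\langle f,g\rangle=\int\bar fg$. We consider the equation
\begin{equation}
\label{dirac}
\D_0f=pf,\qquad \D_0=-j\bar\partial,
\end{equation}
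with a complex potential $p\in L^2$. Its solutions may be multiplied by quaternions from the right. For real $p$ and $f=\psi_1-j\psi_2$ it is the Dirac equation of the Weierstrass representation used in \cite{T15}. Green's formula reads
\begin{equation}
\label{green}
\int_{|k|<R}\big(\bar g\,\D_0h-\overline{\D_0g}\,h\big)=-\frac12\int_{|k|=R}\bar g\,jk\,h\,d\varphi .
\end{equation}

The inverse of $\D_0$ is the symmetric operator $G=Cj$, which is bounded from $L^{4/3}$ to $L^4$. For $w\in L^4$ the operators $wC:L^{4/3}\to L^2$ and $Cw:L^2\to L^4$ are compact, by Rellich's theorem, approximation of $w$ and duality. So for $w\ge0$
$$
K=K_w=wGw
$$
is a compact self-adjoint operator on $L^2(\C;\HH)$, continuous in $w\in L^4$. Its spectrum is symmetric, since $Ki=-iK$.

A {\sl zero mode} is a nonzero solution $f\in L^4$ of (\ref{dirac}), or equivalently of $f=Gpf$. If there is one, we call $p$ {\sl exceptional}. Write $p=uw^2$ with $|u|=1$, $w\ge0$, and put
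$$
N_p=C\bar p\,\bar Cp=-(Gp)^2 .
$$
Since $Gp$ anticommutes with $i$, the potential $p$ is exceptional if and only if $1+N_p$ is not invertible on $L^4$. The substitution $h=uwf$ shows that this is also equivalent to non-invertibility of $\bar u-K$. Taking adjoints, we see that $p$ and $\bar p$ are exceptional simultaneously.

\begin{lemma}
\label{radial}
Let $w\in L^4$ be radial and nonnegative. Then $\|K\|\le2\int_0^\infty w^2d\rho$. If $\|K\|=1$, then
\begin{enumerate}
\item
$\ker(1-K)=\xi\HH$ and $\ker(1+K)=i\xi\HH$, where $\xi=wf$ and $f=f_1(\rho)+f_2(\rho)e^{-i\varphi}j$ is a zero mode of $w^2$, with $f_1,f_2$ real and $f_1>0$ a.e. on $\{w>0\}$;
\item
if $|u|=1$, then $uw^2$ is exceptional if and only if $u$ is constant a.e. on $\{w>0\}$.
\end{enumerate}
\end{lemma}

\pf
We have $K=Bj$ and $K^2=BB^*$, where $B=wCw$. Identify $h(\rho)e^{in\varphi}$ with $\sqrt\rho\,h\in L^2(d\rho)$. Since $\bar\partial=\frac12e^{i\varphi}(\partial_\rho+i\rho^{-1}\partial_\varphi)$, the operator $B$ maps the $n$th harmonic to the $(n-1)$st. It acts as $B_{-n}$ for $n\le0$ and as $-B_{n-1}^*$ for $n\ge1$, where
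$$
B_lh(\rho)=2w(\rho)\int_0^\rho(s/\rho)^{l+1/2}w(s)h(s)\,ds .
$$
The Hilbert--Schmidt norms of the $B_l$ give the bound for $\|K\|$.

Let $\|K\|=1$. The kernels are nonnegative and, where nonzero, strictly decrease with $l$. So $\|B_l\|<\|B_0\|=1$ for $l\ge1$. The kernel of $B_0^*B_0$ is positive a.e. on $\{w>0\}^2$. By the Perron--Frobenius theorem its eigenvalue $1$ is simple, with an eigenfunction $h_0$ positive on $\{w>0\}$. Hence $\ker(1-K^2)$ has dimension two over $\HH$, and statement 1 holds with $\xi=\rho^{-1/2}(h_0+(B_0h_0)e^{-i\varphi}j)$ and $f=G[w\xi]$.

If $\bar uh=Kh$ and $h\ne0$, then $\|Kh\|=\|h\|$, so $h=\xi c+i\xi d$ with $(c,d)\in\HH^2\setminus\{0\}$. For $\bar u=e^{2i\vartheta}$ the equation becomes $\xi(c\sin\vartheta+d\cos\vartheta)=0$, which fixes $\vartheta$ modulo $\pi$ on $\{w>0\}$. Conversely, for constant $\vartheta$ the function $e^{i\vartheta}f$ is a zero mode.
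\epf

\subsection{Zero modes and the round sphere}

The next two statements are versions of B\"ar's inequality \cite{Bar} and of the Pl\"ucker estimate \cite{FLPP}; for the case of equality see also \cite{BMW}. For bounded $p=O(|k|^{-2})$ put $\Phi_p=\frac2\pi\log|k|*|p|^2$. Then
$$
\partial\bar\partial\Phi_p=|p|^2,\qquad \Phi_p=\frac2\pi M(p)\log|k|+O(1)\quad\mbox{as }k\to\infty .
$$

\begin{lemma}
\label{order}
Let $p=O(|k|^{-2})$ be smooth, and let $f=O(|k|^{-n})$ be a nonzero solution of (\ref{dirac}). Then $M(p)\ge\pi n$. If $n=1$ and $M(p)=\pi$, then $|f|^2$ is a multiple of some $Q_{\lambda,a}$.
\end{lemma}

\pf
We have $\bar\partial f=\bar pjf$. Where $f\ne0$, write $\partial f=(\omega+\tau j)f$ with complex $\omega,\tau$. Then $\omega=\partial\log|f|^2$. Using $\bar\partial j=j\partial$ and comparing the complex parts of $(\bar\partial\partial f)f^{-1}$ and $(\partial\bar\partial f)f^{-1}$, we get $\bar\partial\omega-|\tau|^2=-|p|^2$. So $v=\log|f|^2+\Phi_p$ satisfies $\partial\bar\partial v=|\tau|^2$ wherever $v\ne-\infty$, and therefore $v$ is subharmonic on $\C$. At infinity $v\le(\frac2\pi M(p)-2n)\log|k|+O(1)$, and the maximum principle gives $M(p)\ge\pi n$.

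If $n=1$ and $M(p)=\pi$, then $v$ is bounded above, hence constant. So $f$ has no zeros, $|f|^{-1}=O(|k|)$ and $\tau=0$. The last equality means that $\partial(f/|f|^2)=0$. Thus $f/|f|^2=\bar kc_1+c_0$ with $c_0,c_1\in\HH$, and the claim follows.
\epf

A zero mode $f=Gpf$ of $p\in\Sch$ is smooth and has an asymptotic expansion in powers of $1/k$. By Lemma \ref{order} the expansion is not zero. So after multiplication by a quaternion
\begin{equation}
\label{lead}
f=k^{-n}(1+o(1))\quad\mbox{as }k\to\infty,\qquad n\ge1 .
\end{equation}

\begin{proposition}
\label{sharp}
We have $\pi\|K_w\|^2\le M(w^2)$. The exceptional potentials $p\in L^2$ with $M(p)\le\pi$ are exactly the $cQ_{\lambda,a}$ with $c\in\C$, $|c|=1$.
\end{proposition}

\pf
For $0\ne w\in C_0^\infty$ the potential $w^2/\|K_w\|$ is exceptional, so Lemma \ref{order} gives the inequality. It extends to $w\in L^4$ by continuity.

The potential $Q$ has the zero mode $Q(1+\bar kj)$. By translation, scaling and Lemma \ref{radial}, all $cQ_{\lambda,a}$ are exceptional.

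Conversely, let $uw^2$ be exceptional with $M(w^2)\le\pi$. Then $\|K\|=1$ and $M(w^2)=\pi$. Take $\xi=K\xi\ne0$ and put $F=w\xi$, $f=GF$, so that $\xi=wf$. For any $F'\in L^{4/3}$ our inequality with the weight $|F'|^{1/3}$ gives $\langle F',GF'\rangle\le\pi^{-1/2}\|F'\|_{4/3}^2$. Therefore
$$
\|\xi\|_2^2=\langle F,GF\rangle\le\pi^{-1/2}\|F\|_{4/3}^2\le\pi^{-1/2}\|w\|_4^2\|\xi\|_2^2=\|\xi\|_2^2 .
$$
Equality in H\"older's inequality allows us to normalize $|\xi|=w^2$. The Euler--Lagrange equation for the maximizer $F$ says that $f$ is a multiple of $|F|^{-2/3}F$, so $f=0$ where $w=0$. Hence $|f|=w$ and $\D_0f=|f|^2f$.

Every $L^4$ solution of $\D_0f=\pm|f|^2f$ is smooth. Indeed, given $4<s<\infty$, write $\pm|f|^2=p_1+p_2$, where $p_1$ is bounded with compact support and $\|p_2\|_2$ is so small that $Gp_2$ is a contraction on $L^4$ and on $L^s$. Then $f=(1-Gp_2)^{-1}Gp_1f\in L^s$, and elliptic regularity applies. The function $\tilde f=k^{-1}f(1/k)\in L^4$ satisfies $\D_0\tilde f=-|\tilde f|^2\tilde f$ for $k\ne0$, and also across $k=0$ because $\tilde f\in L^2_{\rm loc}$. So it is smooth too, and $f=O(1/|k|)$.

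Now Lemma \ref{order} and $M(w^2)=\pi$ give $w^2=Q_{\lambda,a}$, and $u$ is constant by Lemma \ref{radial}.
\epf

\section{The scattering transform}

\subsection{Definition and estimates in $L^2$}

Given a function $r(k)$ in $L^2$, put
$$
e_z=e^{kz-\bar k\bar z},\quad r^t=e^{t(k^3-\bar k^3)}r,\quad\theta=kz+k^3t,\quad p=e_zr^t=e^{\theta-\bar\theta}r .
$$
Let $Z(r)$ be the set of $(z,t)$ for which $p$ is exceptional, and $E(r)$ the set of $z$ for which $e_zr$ is exceptional. We call $r$ {\sl regular} if $E(r)$ is empty, and {\sl Hermitian} if $r(-k)=\overline{r(k)}$.

For $h\in L^1$ we have
\begin{equation}
\label{osc}
\int e^{\pm(\theta-\bar\theta)}h\to0\quad\mbox{as }|z|+|t|\to\infty .
\end{equation}
It suffices to check this for $h\in C_0^\infty$. For $|t|\to\infty$ it holds uniformly in $z$ by van der Corput's lemma in the variable ${\rm Im}\,k$, and for bounded $t$ it is the Riemann--Lebesgue lemma.

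Thus in $N_p=(Cw)\bar u(w\bar Cw)uw$, where $w=|r|^{1/2}$, the factor $\bar u$ tends weakly to zero and stands between two fixed compact operators. So $\|N_p\|_{L^4\to L^4}\to0$ as $|z|+|t|\to\infty$. Since $N_p$ is a bounded quadratic function of $p\in L^2$, we conclude that

\begin{itemize}
\item[$(*)$]
{\sl $Z(r)$ is compact. On any closed set of $(z,t)$ disjoint from $Z(r)$ the operators $(1+N_p)^{-1}$ and $(1-Gp)^{-1}$ are uniformly bounded, and this remains true uniformly under small $L^2$ perturbations of $r$.}
\end{itemize}

In particular, regularity is an open condition.

For $r\in\Sch$ and $(z,t)\notin Z(r)$ let $\mu=\alpha+\beta j\in1+L^4$ solve $\mu=1+Gp\mu$. Thus
$$
\alpha_{\bar k}=-\bar p\bar\beta,\quad\beta_{\bar k}=\bar p\bar\alpha,\qquad
\alpha\sim1+\sum_{n\ge1}a_nk^{-n},\quad\beta\sim\sum_{n\ge1}b_nk^{-n},
$$
where $a_n+b_nj=\frac1\pi\int k^{n-1}jp\mu$. The function $\mu$ is smooth in $(k,z,t)$, and the expansions may be differentiated in $(z,t)$. The {\sl scattering transform} is defined by $\T r^t(z)=b_1$. We shall use the quaternion
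\begin{equation}
\label{W}
W(p)=\frac1\pi\int p\mu=\frac1\pi\langle w,(\bar u-K)^{-1}w\rangle=\bar b_1-\bar a_1j .
\end{equation}
It satisfies $W(\bar p)=\overline{W(p)}$. Also $b_1$ does not change when $p(k)$ is replaced by $p(-k)$, because $\mu$ becomes $\alpha(-k)-\beta(-k)j$. Hence $\T$ takes Hermitian functions to real ones and real functions to Hermitian ones.

Let $\F r(z)=\frac1\pi\int\bar e_z\bar r$; this Fourier transform preserves $M$. Substituting $\bar\alpha=1-\bar C[p\beta]$ and $\beta=(1+N_p)^{-1}C[\bar p]$ into $b_1=\frac1\pi\int\bar p\bar\alpha$, we obtain
\begin{equation}
\label{L2}
\T r^t=\F r^t+\frac1\pi\int\bar C[\bar p]\;p\;(1+N_p)^{-1}C[\bar p].
\end{equation}
The following argument is modelled on the defocusing theory of \cite{NRT}.

\begin{proposition}
\label{lip}
For every $r\in L^2$, formula (\ref{L2}) defines $\T r^t$ a.e. outside $E(r^t)$, and
\begin{enumerate}
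\item
if $\Lambda\times J\subset\C\times\R$ is closed and disjoint from $Z(r)$, then for $r'$ near $r$
$$
\sup_{t\in J}\|\T r'^{\,t}-\T r^t\|_{L^2(\Lambda)}\le c\|r'-r\|_2;
$$
\item
$\|\T r^t-\F r^t\|_2\to0$ as $t\to\pm\infty$.
\end{enumerate}
\end{proposition}

\pf
Let $2<s<\infty$ and $1/s+1/s'=1$. By the Hausdorff--Young inequality,
$$
\|C[\bar p]\|_{L^s(dk)}^{s'}\le c\,\big(|\cdot|^{-s'}*|\F r^t|^{s'}\big)(z).
$$
The Hardy--Littlewood--Sobolev inequality from $L^{2/s'}$ to $L^{s/s'}$ now gives
\begin{equation}
\label{hls}
\|C[\bar p]\|_{L^s(dk\,dz)}\le c_s\|r\|_2,
\end{equation}
and the same holds for $\bar C[\bar p]$. By H\"older's inequality and $(*)$, the norm in $L^2(\Lambda)$ of the last term of (\ref{L2}) is at most
$$
c\,\|\bar C[\bar p]\|_{L^4(dk\,dz)}\,\|r\|_2\,\|C[\bar p]\|_{L^4(dk\,dz)} .
$$
Varying the four factors in (\ref{L2}) one at a time gives statement 1.

For statement 2 we show that $\|C[\bar p]\|_{L^4(dk\,dz)}\to0$. By (\ref{hls}) we may take $r\in C_0^\infty$. Then the functions $\bar r(\cdot)/(k-\cdot)$, $k\in\C$, form a precompact subset of $L^1$, so $\sup_{k,z}|C[\bar p]|\to0$ by (\ref{osc}). It remains to interpolate with (\ref{hls}) for $s=3$.
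\epf

Note that $\F r^t$ solves the linear part of (\ref{mnv}).

\subsection{Schwartz potentials}

Statement 3 below is obtained by the $\bar\partial$-dressing method; compare \cite{Bog,P14}.

\begin{proposition}
\label{ist}
Let $r\in\Sch$ and $q(z,t)=\T r^t(z)$.
\begin{enumerate}
\item
The function $q$ is smooth outside $Z(r)$. It decays with all its derivatives faster than any power of $|z|$, locally uniformly in $t$.
\item
$\T$ is a continuous involution of the set of regular functions in $\Sch$.
\item
If $r$ is Hermitian, then $U=q$ and $V=-a_{1,z}$ satisfy (\ref{mnv}) outside $Z(r)$. They form a Schwartz solution on every interval on which $r^t$ is regular.
\end{enumerate}
\end{proposition}

\pf
1) The function $W$ is real-analytic on the non-exceptional part of $L^1\cap L^2$, and its derivatives are bounded in terms of the norms of $p$ and $(1-Gp)^{-1}$. So $q$ is smooth, and by $(*)$ each of its derivatives is bounded for large $z$. By interpolation on unit balls it suffices to prove that $q$ itself decays rapidly.

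Put $\gamma=\bar e_z\bar\beta$ and $R_z=\bar e_z\bar Ce_z$. Then
$$
\alpha=1-C[\overline{r^t}\gamma],\qquad\gamma=R_z[r^t\alpha].
$$
The convolutions $R_z:L^{4/3}\to L^4$ are uniformly bounded, and $zR_zh=h-R_zh_k$. So $R_z:W^{n+1,4/3}\to W^{n,4}$ has norm $O(1/|z|)$. The operator $C\overline{r^t}:W^{n,4}\to W^{n+1,4}$ is bounded. The Neumann series now gives, for every $n$,
\begin{equation}
\label{large}
\|\alpha-1\|_{W^{n,4}}+\|\gamma\|_{W^{n,4}}=O(1/|z|)\quad\mbox{as }z\to\infty .
\end{equation}
Integration by parts in $\bar q=\frac1\pi\int e_zr^t\alpha$ gives $q=O(|z|^{-n})$.

These bounds are uniform along a sequence converging in $\Sch$ to a regular function. The transforms are then bounded in $\Sch$ and converge pointwise, so they converge in $\Sch$. This is the continuity in statement 2.

2) The pair $(X,Y)=e^\theta(\alpha,\beta)$ solves the system $X_{\bar k}=-\bar r\bar Y$, $Y_{\bar k}=\bar r\bar X$, which does not contain $z$ or $t$. The operations taking $(X,Y)$ to
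$$
(X_z,Y_{\bar z}),\quad(X_{\bar z},Y_z),\quad(X_t,Y_t),\quad(-Y,X),\quad(cX,\bar cY),\ \ c=c(z,t),
$$
preserve its solutions. Outside $Z(r)$ a solution of the form $e^\theta O(1/k)$ vanishes. Applying this to $(X_{\bar z}+\bar qY,\,Y_z-qX)$, we find
\begin{equation}
\label{dual}
\alpha_{\bar z}=-\bar q\beta,\qquad\beta_z+k\beta=q\alpha,\qquad\mbox{and so}\quad a_{1,\bar z}=-|q|^2 .
\end{equation}

Let $r$ be regular, let $t=0$, and fix $k$. By (\ref{dual}), $\nu=\alpha+\gamma j$ solves (\ref{dirac}) in the variable $z$ with the potential $e^{kz-\bar k\bar z}q$. The equation for $e^{kz}\nu$ does not contain $k$. Hence $\nu_n=(z+\partial/\partial\,{\rm Re}\,k)^{n-1}\nu$ solves the same equation as $\nu$, and $\nu_n=z^{n-1}(1+o(1))$ by (\ref{large}).

If this potential were exceptional, its conjugate would have a zero mode $g=z^{-n}(1+o(1))$. Then (\ref{green}) with $h=\nu_n$ would give $0=-\pi j$ in the limit. So $q$ is regular. Since $\gamma_k+z\gamma=r\alpha$, (\ref{large}) gives $\T q(k)=\lim_{z\to\infty}z\gamma=r(k)$.

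3) Now $q=U$ is real, and $V_{\bar z}=(U^2)_z$ by (\ref{dual}). Put $L=\partial_t-\partial_z^3-\partial_{\bar z}^3$ and $h=a_2-a_1^2/2$. Using (\ref{dual}) we compute
\begin{align*}
e^{-\theta}LX&=3kV-3(a_{2,z}+a_{1,zz})+O(k^{-1}),\\
e^{-\theta}LY&=L\beta-3k(U\alpha)_z\\
&=-3kU_z-3(Ua_1)_z+k^{-1}\big(LU-3(Ua_2)_z\big)+O(k^{-2}).
\end{align*}
It follows that, with $c=3V_z-3h_z$,
\begin{align*}
LX&=3VX_z+3U_{\bar z}Y_{\bar z}+cX-3U\bar VY,\\
LY&=3\bar VY_{\bar z}-3U_zX_z+\bar cY+3UVX,
\end{align*}
because the differences of the two sides form a solution of the form $e^\theta O(1/k)$. The coefficient of $k^{-1}$ in the second equation gives
$$
LU=3VU_z+3\bar VU_{\bar z}+(3h_z+\bar c)U .
$$
This is (\ref{mnv}) provided that $h=V/2$.

By (\ref{dual}), $b_2=Ua_1-U_z$ and $a_{2,\bar z}=-Ub_2$, so $h_{\bar z}=UU_z=V_{\bar z}/2$. By (\ref{large}), $a_n=-\frac1\pi\int k^{n-1}\overline{r^t}\gamma\to0$ as $z\to\infty$. If $r^t$ is regular, Liouville's theorem gives $a_1=-C[U^2]$, hence $V=C[(U^2)_z]$, and then $h=V/2$.

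In general, replace $r$ by $sr$ with real $s$. At a fixed point $(z,t)$ the quantity $h-V/2$ is meromorphic in $s$, because $\alpha=(1+s^2N_p)^{-1}1$. It vanishes for small $s$, when $sr^t$ is regular. Hence it vanishes for $s=1$.
\epf

\subsection{Exceptional points and the loss of mass}

\begin{proposition}
\label{trace}
For $r\in\Sch$ the set $E(r)$ is finite. There are positive integers $n(z)$, $z\in E(r)$, such that the measure
$$
\sigma_r=|\T r|^2dx\,dy+\pi\sum_{z\in E(r)}n(z)\delta_z
$$
has total mass $M(r)$ and depends weakly continuously on $r\in\Sch$.
\end{proposition}

\pf
Let $p=e_zr$. The kernel of $N_p$ is $\kappa(k,k')p(k')$, where
$$
\kappa(k,k')=\frac1{\pi^2}\int\frac{\overline{p(l)}\,d^2l}{(k-l)(\bar l-\bar k')},\qquad|\kappa|\le c\Big(1+\log^+\frac1{|k-k'|}\Big).
$$
So $N_p$ is a Hilbert--Schmidt operator on $L^2$ with the weight $(1+|k|^2)^{-2}$, with range in $L^4$, and it depends smoothly on $p\in\Sch$. The regularized determinant $\Delta(z)=\det_2(1+N_p)$ is smooth and vanishes exactly on $E(r)$. It is real, because $(C\bar p)(\bar Cp)$ and its complex conjugate $(\bar Cp)(C\bar p)$ have the same nonzero eigenvalues with the same multiplicities. It tends to $1$ as $z\to\infty$, by the Riemann--Lebesgue lemma for $\kappa$ and dominated convergence.

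Outside $E(r)$ we have Perry's formula \cite{P16}
\begin{equation}
\label{perry}
\partial_z\log|\Delta|=-a_1-\frac1\pi\int\bar p\,\bar C[p].
\end{equation}
To check it we may assume, by continuity, that $r$ is supported in a disc, and work in $L^2$ of that disc. Then
$$
\partial_zN_p=(kC-Ck)\bar p\,\bar Cp+(N_pk-kN_p),
$$
and $kC-Ck$ maps $h$ to the constant $\frac1\pi\int h$. The second summand does not contribute to $\partial_z\log|\Delta|={\rm tr}\big(((1+N_p)^{-1}-1)\partial_zN_p\big)$. The first contributes $\frac1\pi\int\bar p\,\bar C[p(\alpha-1)]$, which is (\ref{perry}).

The $\bar z$-derivative of $\frac1\pi\int\bar p\,\bar C[p]$ is $|\F r|^2$. By (\ref{dual}), $v=\log|\Delta|+\Phi_{\F r}$ satisfies $\partial\bar\partial v=|\T r|^2$ wherever $v\ne-\infty$. So $v$ is subharmonic on $\C$. Since $v=\frac2\pi M(r)\log|z|+O(1)$ at infinity, the measure $\sigma_r=\partial\bar\partial v$ has total mass $M(r)$.

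For $z_0\in E(r)$ the Lelong number $d=\lim_{\delta\to0}\max_{|z-z_0|=\delta}v/\log\delta$ is finite, and $\sigma_r(\{z_0\})=\pi d/2$. It equals the order of vanishing of $\Delta$ at $z_0$. Let $P(z-z_0)$ be the leading Taylor term of $\Delta$. Rescaling the function $e^v|z-z_0|^{-d}$, which is subharmonic for $z\ne z_0$, we see that $|P(z)|/|z|^d$ is subharmonic for $z\ne0$. It attains its maximum, so it is constant. As $P$ is a real polynomial,
\begin{equation}
\label{taylor}
d=2n,\qquad P(z)=c|z|^{2n},\quad c\ne0 .
\end{equation}
Each point of $E(r)$ therefore carries a mass $\pi n\ge\pi$, and $E(r)$ is finite.

Finally, along a convergent sequence in $\Sch$ the functions $e^v$ converge locally uniformly. So the subharmonic functions $v$ converge in $L^1_{\rm loc}$, and the measures converge weakly.
\epf

\begin{theorem}
\label{th1}
The regular functions form an open dense subset of the real Schwartz space. Let $U_0$ be one of them, $r=\T U_0$ and $U(t)=\T r^t$. Then
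\begin{enumerate}
\item
$U(0)=U_0$, and $U$ is a smooth solution of (\ref{mnv}) outside the compact set $Z(r)$. It is a Schwartz solution on every time interval free of points of $Z(r)$, and it scatters;
\item
for every $t$ the slice $Z_t=E(r^t)$ of $Z(r)$ is finite, and there are positive integers $n(z,t)$ such that
$$
\int U(t)^2dx\,dy=M(U_0)-\pi\sum_{z\in Z_t}n(z,t);
$$
\item
the measure $U(t)^2dx\,dy+\pi\sum_{z\in Z_t}n(z,t)\delta_z$ is weakly continuous in $t$.
\end{enumerate}
\end{theorem}

\pf
Everything except density follows from $(*)$ and Propositions \ref{lip}--\ref{trace}.

Suppose that a nonempty open set $O$ of real functions $r\in\Sch$ has no regular element. By $(*)$ and Proposition \ref{trace}, after a small perturbation of $r$ all exceptional points lie near the old ones, and the sum of the multiplicities near an old point $z$ is at most $n(z)$. We shrink $O$ three times: first to a neighbourhood of an element with the least total multiplicity, then of an element with the greatest number of exceptional points, and then of an element with the least dimension of the space of zero modes at a chosen point. We obtain a continuous function $z(r)\in E(r)$ on $O$ for which the multiplicity $n$ and that dimension are constant.

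Fix $r\in O$ and put $z_0=z(r)$, $p_0=e_{z_0}r$. Take zero modes $f$ of $p_0$ and $g$ of $\bar p_0$, normalized as in (\ref{lead}) with exponents $n_1$ and $n_2$. For a real $\eta\in C_0^\infty$ put $z_\varepsilon=z(r+\varepsilon\eta)$ and $p_\varepsilon=e_{z_\varepsilon}(r+\varepsilon\eta)$.

All derivatives of order $2n-1$ of the perturbed determinant vanish at $z_\varepsilon$. For the polynomial (\ref{taylor}) these derivatives are linear forms with no common nontrivial zero. Hence $z_\varepsilon-z_0=O(\varepsilon)$, and $(z_\varepsilon-z_0)/\varepsilon$ tends to some $\tau\in\C$ along a sequence.

Since the dimension is constant, there are zero modes $f_\varepsilon$ of $p_\varepsilon$ converging to $f$ in $L^4$. By (\ref{green}), $\int\bar g(p_\varepsilon-p_0)f_\varepsilon=0$. Dividing by $\varepsilon$ and passing to the limit, we get
$$
\int\eta\,\bar g\,e_{z_0}f=\int\bar g\,(\bar\tau\bar k-\tau k)p_0f .
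$$
By (\ref{green}) with $h=\tau kf$, the right side is $-\pi j\tau$ if $n_1=n_2=1$, and zero otherwise. As $\eta$ is arbitrary, $\bar g\,e_{z_0}f$ takes values in $\C j$. This contradicts its asymptotics $\bar k^{-n_2}k^{-n_1}e_{z_0}(1+o(1))$.
\epf

\section{Solutions of mass at most $\pi$}

Let $\Omega$ be the set of regular $r\in L^2$ with $M(r)\le\pi$. By Proposition \ref{sharp}, the other elements of this ball are
\begin{equation}
\label{lumps}
c\,e_{-z_0}Q_{\lambda,a},\qquad|c|=1 .
\end{equation}
None of them is a Schwartz function. Each has mass $\pi$ and the single exceptional point $z_0$.

The transform of (\ref{lumps}) vanishes. Indeed, we may take $z_0=0$, and then for $z\ne0$
$$
\alpha=1-\frac{\bar k-\bar a}{z(\lambda^2+|k-a|^2)},\qquad\bar\beta=\frac pz .
$$
So $\int_{|k|<R}p\alpha=\int_{|k|<R}\partial_k\bar\beta\to0$ as $R\to\infty$, and the right side of (\ref{L2}) is zero.

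It follows that

\begin{itemize}
\item
{\sl $\T$ is a continuous involution of $\Omega$ which preserves the mass and interchanges real and Hermitian functions.}
\end{itemize}

To see this, approximate $r\in\Omega$ by Schwartz functions $r_n$ of mass less than $\pi$, real or Hermitian if $r$ is. By Propositions \ref{lip}--\ref{trace}, $\T r_n\to\T r$, $M(\T r)=M(r)$ and $\T\T r_n=r_n$. If $\T r$ had the form (\ref{lumps}), then by Proposition \ref{lip} the functions $\T\T r_n$ would tend to zero in $L^2$ outside every neighbourhood of one point. This would give $r=0$, while $M(r)=\pi$. Hence $\T r\in\Omega$ and $\T\T r=r$.

By Lemma \ref{radial}, $Z(Q)=\{(0,0)\}$. So
$$
U_*(t)=\T\left(\frac{e^{t(k^3-\bar k^3)}}{1+|k|^2}\right),\qquad t\ne0,
$$
is real and has mass $\pi$. By Proposition \ref{lip} it tends to $\T Q=0$ in $L^2(\{|z|\ge\delta\})$ for every $\delta>0$. Thus
\begin{equation}
\label{delta}
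U_*(t)^2dx\,dy\to\pi\delta_0\quad\mbox{weakly as }t\to0 .
\end{equation}

\begin{theorem}
\label{th2}
Let $U_0\in L^2$ be real with $M(U_0)\le\pi$, and suppose that it is not one of the stationary solutions $Q_{\lambda,a}$. Then there is a unique maximal $L^2$-solution with $U(0)=U_0$, and exactly one of the following holds:
\begin{enumerate}
\item
$U$ is global and scatters;
\item
$M(U_0)=\pi$, and $U$ is obtained from $U_*|_{t<0}$ or $U_*|_{t>0}$ by a symmetry (\ref{sym}).
\end{enumerate}
The second case occurs for $U_0=U_*(t_0)$, $t_0\ne0$. If $U_0\in\Sch$, then the first case holds and $U$ is a Schwartz solution on $\R$.
\end{theorem}

\pf
The real functions among (\ref{lumps}) are the $Q_{\lambda,a}$. So $U_0\in\Omega$, and $r=\T U_0\in\Omega$ is Hermitian. Let $I\ni0$ be the maximal interval on which $r^t\in\Omega$, and put $U(t)=\T r^t$. If $U_0\in\Sch$, then $r^t\in\Sch$ for all $t$. In that case $I=\R$, and $U$ is a Schwartz solution by Theorem \ref{th1}.

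In general, let $J\subset I$ be a compact interval containing $0$, and let real Schwartz functions $U_{0,n}$ tend to $U_0$ in $L^2$. For large $n$ they are regular, $r_n=\T U_{0,n}\to r$, and $r_n^t$ is regular for $t\in J$ by $(*)$. The unique Schwartz solution on $J$ with the data $U_{0,n}$ is $\T r_n^t$, and it tends to $U$ uniformly on $J$ by Proposition \ref{lip}. This proves existence and uniqueness on $I$.

If $I=\R$, then $U$ scatters by Proposition \ref{lip}. If $t_*$ is a finite endpoint of $I$, then $r^{t_*}$ is a Hermitian function of the form (\ref{lumps}), that is, $r^{t_*}=\pm e_{-z_0}Q_{\lambda,0}$ with $\lambda>0$. Rescaling $k$, we get $U=\pm\lambda U_*(\lambda(z-z_0),\lambda^3(t-t_*))$. By (\ref{delta}) this has no limit in $L^2$ as $t\to t_*$, so $I$ is the maximal interval of existence. For $U_0=U_*(t_0)$ we have $r^{-t_0}=Q$, so this case does occur.
\epf

\section{Blowing up solutions and their geometry}

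\subsection{Scattering data with one exceptional point}

Fix $m>\pi$. The ratio $M(r)/\|K_{\sqrt r}\|^2$ is continuous on the convex set of nonzero radial functions $r\ge0$ in $C_0^\infty$, and it does not change when $r$ is multiplied by a positive constant. It tends to $\pi$ as $r\to Q$ in $L^2$. By Lemma \ref{radial} it is unbounded on the functions $\delta^{-1}\eta((\rho-1)/\delta)$, $\delta\to0$, where $\eta$ is a bump function. So we may fix a radial $r=w^2\in C_0^\infty$ with
$$
M(r)=m,\qquad\|K\|=1 .
$$
The function $e^{\theta-\bar\theta}$ is constant on an open set only for $z=t=0$. By Lemma \ref{radial},
$$
Z(r)=\{(0,0)\}.
$$
We normalize the zero mode $f$ of that lemma by $\int rf=\int rf_1=\pi$.

For $p$ near $r$ in $L^1\cap L^2$ consider the system
\begin{equation}
\label{border}
g=S+Gpg,\qquad\int pg=\pi
\end{equation}
for the unknown $(S,g-S)\in\HH\oplus L^4$. Its linear part is the identity plus a compact operator. Pairing the first equation with $rf$ and using $Grf=f$, we obtain
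\begin{equation}
\label{S}
\pi S=\int\bar f\,(r-p)\,g .
\end{equation}
So for $p=r$ a solution of the homogeneous system has $S=0$, hence $g\in f\HH$, and then $g=0$. Therefore (\ref{border}) has a unique solution for all $p$ near $r$. It is real-analytic in $p$, with $S=0$ and $g=f$ at $p=r$.

If $S=0$, then $g$ is a zero mode. Conversely, a zero mode $h$ has $\int ph\ne0$, since the homogeneous system has no nontrivial solution; so $g\in h\HH$ and $S=0$. If $S\ne0$, then $\mu=gS^{-1}$. Thus

\begin{itemize}
\item
{\sl $p$ is exceptional exactly when $S(p)=0$, and otherwise $W(p)=S(p)^{-1}$.}
\end{itemize}

\begin{lemma}
\label{jet}
For $p=e^{\theta-\bar\theta}r$ there is $c_0>0$ such that
$$
S=c_0t^2-zj+O(|z|^2+|z||t|+|t|^3).
$$
\end{lemma}

\pf
By (\ref{S}), the linear part of $S$ is
$$
-\frac2\pi\int r\,({\rm Im}\,\theta)\,\bar fif,\qquad\mbox{where}\quad\bar fif=i(f_1^2-f_2^2)+2if_1f_2e^{-i\varphi}j .
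$$
After integration in $\varphi$ there remains $-4zj\int_0^\infty rf_1f_2\rho^2d\rho$. The Dirac equation gives $(\rho f_2)'=2\rho rf_1$, so $\rho f_2$ increases from $0$ to $1$. Hence the linear part is $-zj$.

Now let $z=0$, so that $p=e^{it\chi}r$ with $\chi=2\,{\rm Im}\,k^3$. Write $g=f+tg_1+O(t^2)$ and put $y=i\chi wf$, $h=wg_1+y$. Differentiation of (\ref{border}) gives $wg_1=Kh$, so $y=h-Kh$. By (\ref{S}) the coefficient of $t^2$ in $\pi S$ is
$$
\langle y,wg_1\rangle+\frac12\|y\|^2=\frac12\langle h-Kh,h+Kh\rangle=\frac12\big(\|h\|^2-\|Kh\|^2\big)\ge0 .
$$
If it were zero, then $h$, and hence $y$, would lie in $\ker(1-K^2)$. The complex components of elements of this kernel contain only the angular harmonics $0$ and $-1$. Those of $y\ne0$ contain only the harmonics $\pm3$ and $-1\pm3$. So the coefficient is positive.
\epf

\subsection{Shrinking spheres}

Let $r'\in\Sch$ be Hermitian and close to $r$, let $U(t)=\T r'^{\,t}$, and write $S(z,t)=S(e^{\theta-\bar\theta}r')$ for $(z,t)$ near the origin. By (\ref{W}), $S^{-1}=U-\bar a_1j$. Hence $S$ takes values in $\R\oplus\C j=\R^3$:
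\begin{equation}
\label{inv}
S=\lambda-\zeta j,\qquad U=\frac{\lambda}{\lambda^2+|\zeta|^2},\qquad a_1=-\frac{\bar\zeta}{\lambda^2+|\zeta|^2}.
\end{equation}
So $S(\cdot,t)$ is a moving piece of surface in $\R^3$, and $U$ is a coordinate of its inversion. As for the Enneper surface in \cite{T15}, a singularity appears when the surface meets the origin. By Lemma \ref{jet}, for $r'=r$ it touches the origin and turns back. We shall perturb $r$ so that it crosses the origin twice.

We say that {\sl a sphere shrinks} at $(z_*,t_*)$ with scale $\ell(t)$ if $U(t_*)$ is bounded and there is a curve $z(t)$ such that, as $t\to t_*$, we have $z(t)\to z_*$, $\ell(t)\to0$ and
\begin{equation}
\label{bubble}
\|U(t)-Q_{\ell(t),z(t)}-U(t_*)\|_2\to0,\qquad|\ell(t)|\,\|U(t)\|_\infty\to1 .
\end{equation}
Since $Q_{\ell(t),z(t)}$ tends weakly to zero, the mass then drops by exactly $\pi$ at $t_*$.

\begin{theorem}
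\label{th3}
Let $m>\pi$.
\begin{enumerate}
\item
There is a solution of (\ref{mnv}) which is real-analytic outside the point $z=t=0$, is a Schwartz solution for $t<0$ and for $t>0$, and satisfies
$$
\int U^2dx\,dy=\begin{cases}m&\mbox{for }t\ne0,\\ m-\pi&\mbox{for }t=0.\end{cases}
$$
At the singular point a sphere shrinks with scale $\ell(t)\sim c_0t^2$, $c_0>0$.
\item
There is an open set of regular real Schwartz data, containing compactly supported functions of mass $m$, for which the solution of Theorem \ref{th1} has exactly two singular points. They lie at different positive times, and at each of them a sphere shrinks with scale $\ell(t)\sim c(t-t_*)$, $c\ne0$.
\end{enumerate}
\end{theorem}

\pf
1) Take $U(t)=\T r^t$. By Propositions \ref{ist} and \ref{trace} it solves (\ref{mnv}) outside the origin and is a Schwartz solution of mass $m$ for $t\ne0$. It is real-analytic because $r$ has compact support, so that $p\in L^1\cap L^2$ is analytic in $(z,t)$.

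By Lemma \ref{jet} and the implicit function theorem, there is a small box $|z|\le\delta_1$, $|t|\le\delta_2<1$ in which the equation $\zeta=0$ defines a curve $z=z(t)=O(t^3)$. The function
$$
\ell(t)=\lambda(z(t),t)=c_0t^2+O(t^3)
$$
satisfies $\ell''>0$ for $|t|\le\delta_2$. We verify (\ref{bubble}) in step 3.

2) The map $r'\mapsto S$ is continuous from $\Sch$ to $C^2$ of the box. So for Hermitian $r'$ near $r$ the curve $z(t)$ persists, $\ell''>0$ and $\ell(\pm\delta_2)>0$. By $(*)$ the set $Z(r')$ lies in the box. Hence it consists of the points $(z(t),t)$ with $\ell(t)=0$.

Take a radial bump function $\eta\ge0$ supported outside a disc containing the support of $r$; there $|f|=1/\rho$. Put $r'=c_\varepsilon(r+\varepsilon\eta)$, where $c_\varepsilon=1+O(\varepsilon^2)$ is chosen so that $M(r')=m$. By (\ref{S}),
$$
S(0,0)=-\frac\varepsilon\pi\int\eta|f|^2+O(\varepsilon^2).
$$
Thus $z(0)=O(\varepsilon^2)$, and $\ell(0)<0$ for small $\varepsilon>0$. This inequality persists on a neighbourhood $O$ of $r'$ among Hermitian Schwartz functions. For each element of $O$ the convex function $\ell$ has exactly two zeros, and both are simple.

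By Proposition \ref{ist}, the values at $t=-1$ of the corresponding solutions form an open set of regular real Schwartz functions. It contains a function of mass $m$. Cutting this function off far away and normalizing the mass, we find a compactly supported one. It remains to shift the time by $1$.

3) We first show that in both cases, at a singular point $(z_*,t_*)$,
\begin{equation}
\label{frame}
\zeta_z=1,\qquad\zeta_{\bar z}=\lambda_{\bar z}=0 .
\end{equation}
In case 1 this is Lemma \ref{jet}. In case 2, substituting (\ref{inv}) into $a_{1,\bar z}=-U^2$ gives
$$
(\overline{\zeta_z}-1)\lambda^2-2\lambda_{\bar z}\,\lambda\bar\zeta-\zeta_{\bar z}\,\bar\zeta^2=0 .
$$
Since the zero of $\ell$ is simple, $(\lambda,\zeta)$ are local coordinates near $(z_*,t_*)$. Dividing by $\lambda^2+|\zeta|^2$ and approaching the point along all rays, we get (\ref{frame}).

Put $S_0=\ell(t)-(z-z(t))j$. The real part of $S_0^{-1}$ is $Q_{\ell(t),z(t)}$. By (\ref{frame}),
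$$
|S-S_0|\le c|z-z(t)|\,\big(|z-z(t)|+|t-t_*|\big).
$$
So near the singular point $|S|\ge|S_0|/2$, and
$$
|U-Q_{\ell(t),z(t)}|\le\frac{|S-S_0|}{|S||S_0|}\le2c+\frac{2c|t-t_*|}{(\ell(t)^2+|z-z(t)|^2)^{1/2}} .
$$
For $t=t_*$, when the real part of $S_0^{-1}$ is zero, this shows that $U(t_*)$ is bounded near $z_*$. As $t\to t_*$, the right side is $o(1/|\ell(t)|)$ uniformly. Its $L^2$ norm on the disc $|z-z_*|<\delta$ is $O(\delta+|t-t_*|\,|\log|\ell(t)||^{1/2})$, and the second term tends to zero.

Outside this disc $U(t)\to U(t_*)$ by Proposition \ref{ist}, and $Q_{\ell(t),z(t)}\to0$, both uniformly and in $L^2$. Since $\delta$ is arbitrary, (\ref{bubble}) follows.
\epf

\section{Final remarks}

1) Theorem \ref{th2} is parallel to the theorems of Weinstein \cite{Wei} and Merle \cite{Mer} on the mass-critical nonlinear Schr\"odinger equation. There the blowing up solution of minimal mass is a Schwartz function. Here it is not, and in the Schwartz class the threshold is not attained.

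2) The solution $U_*$ is an analogue of Ozawa's solution \cite{Oz} of the focusing Davey--Stewartson II equation. Propositions \ref{sharp} and \ref{trace} hold for complex potentials, and so they apply to the scattering problem of that equation as they stand.

3) Theorem \ref{th1} leaves out a closed nowhere dense set of Schwartz data, all of mass greater than $\pi$. We do not know whether the loss of mass is quantized for these data too.

\end{document}
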